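\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Modulated invasion waves for Rayleigh--B\'enard convection at all supercritical Rayleigh numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Boussinesq equations between stress-free plates have modulated travelling waves which advance into the unstable conduction state. Such waves exist for every supercritical Rayleigh number, every Prandtl number, every positive speed and every unstable wavenumber. At the marginal stability speed, and at each larger speed, we obtain a wave with the wavenumber predicted by the linear theory, whose leading edge decays at least at the predicted exponential rate. No smallness assumption is made. The buoyancy is switched off on a half-strip, which leads to a Fredholm problem of positive index. A chain of symmetries shows that this problem has an unbounded set of solutions, and the waves are limits of their translates. We also describe the wake of fast waves, under a hypothesis on the dynamics in a periodic cell.
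\end{abstract}

\section{Introduction}

When a fluid layer heated from below is disturbed at one end, convection spreads into the resting fluid behind a front, which creates one roll after another. These fronts were measured by Fineberg and Steinberg \cite{FS}, and their counterparts in Taylor--Couette flow by Ahlers and Cannell \cite{AC}. The marginal stability theory of Dee and Langer \cite{DL} predicts their speed and wavenumber from the linearized equations; see \cite{vS} for a survey. The theory presupposes that the nonlinear equations have a front which is periodic in time in a moving frame. To our knowledge, the existence of such solutions for the equations of convection has remained open away from the onset of instability.

We study this question for Rayleigh's model in the strip $\R\times(0,1)$,
\begin{equation}\label{B}
\begin{aligned}
\omega_t+u\cdot\nabla\omega&=\sigma(\Delta\omega+R\theta_x),\\
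\theta_t+u\cdot\nabla\theta&=\Delta\theta+\psi_x,
\end{aligned}
\qquad \Delta\psi=\omega,\quad u=(-\psi_z,\psi_x),
\end{equation}
with $\omega=\theta=\psi=0$ for $z=0,1$. Here $u$ is the velocity, $1-z+\theta$ is the temperature, and $\sigma,R>0$ are the Prandtl and Rayleigh numbers. We write $U=(\omega,\theta)$, so that $U=0$ is the conduction state.

The linearization at $0$ has a solution proportional to $e^{\lambda t+\nu x}\sin j\pi z$, $j\ge1$, when
\begin{equation}\label{D}
D_j(\lambda,\nu):=K(\lambda+\sigma K)(\lambda+K)+\sigma R\nu^2=0,\qquad K=j^2\pi^2-\nu^2 .
\end{equation}
We call $s\in\R$ a \emph{$j$-unstable} wavenumber if $Rs^2>(s^2+j^2\pi^2)^3$, and simply \emph{unstable} if $j=1$. Unstable wavenumbers exist exactly when $R>R_c:=27\pi^4/4$.

By a \emph{wave} with speed $c>0$ and wavenumber $k>0$ we mean a nonzero smooth solution of \eqref{B}, bounded with all its derivatives, of the form
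\begin{equation}\label{W}
U(t,x,z)=V(\tau,\xi,z),\qquad \tau=kct,\quad \xi=x-ct,
\end{equation}
where $V$ is $2\pi$-periodic in $\tau$ and tends to $0$ uniformly as $\xi\to+\infty$. Thus $U(t+\ell/c,x+\ell,z)=U(t,x,z)$ for $\ell=2\pi/k$. The period need not be minimal. We call the wave \emph{rigid} if $V$ does not depend on $\tau$, and \emph{modulated} otherwise.

Modulated fronts were first constructed for the Swift--Hohenberg equation, by Collet and Eckmann \cite{CE} and by Eckmann and Wayne \cite{EW}. The closest result for a fluid is that of Haragus and Schneider \cite{HS} on the Taylor--Couette problem. All of these are bifurcation results, and they give fronts of small amplitude near onset. At large amplitude, Scheel \cite{Sc} obtained modulated fronts for the Cahn--Hilliard equation from the Conley index and the gradient structure. System \eqref{B} has no comparison principle and no known gradient structure. Its dissipativity and its symmetries will be enough for us.

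Throughout, $\omega,\theta,\psi$ are extended as odd $2$-periodic functions of $z$. For an integer $J\ge1$, we say that $V$ is \emph{of class $J$} if
\[
V(\tau+\pi,\xi,z+1/J)=V(\tau,\xi,z).
\]
Equivalently, $V$ contains only the modes $e^{im\tau}\sin j\pi z$ with $(m,j)$ in
\[
I_J=\{(m,j)\in\Z\times J\mathbb N:\ m+j/J\ \text{is even}\}.
\]
The spatial exponents of the mode $(m,j)$ are the roots of $p_{j,mk}$, where
\[
p_{j,s}(\nu):=D_j\big(c(is-\nu),\nu\big),\qquad s\in\R,
\]
is a polynomial of degree six. Roots are counted with multiplicity. For $c,k>0$, $J\ge1$ and $\gamma\in(0,\pi)$, we shall use two algebraic conditions:
\begin{description}
\item[(H1)] for each $(m,j)\in I_J$, the polynomial $p_{j,mk}$ has no root with $\re\nu=-\gamma$, and at least three roots with $\re\nu<-\gamma$;
\item[(H2)] for some $(m,j)\in I_J$, it has at least four roots with $\re\nu<-\gamma$.
\end{description}

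The paper is organized as follows. Section 2 locates the roots of $p_{j,s}$ and defines the marginal stability speed $c_*$. In Section 3 we show that (H1) and (H2) imply the existence of a wave which decays like $e^{-\gamma\xi}$. In Section 4 we prove that the wave is modulated whenever $R<16R_c$ or $c>\sqrt R/(2\pi)$.

The main results are deduced in Section 5. For all $\sigma>0$ and $R>R_c$, there is a wave for \emph{every} speed and \emph{every} unstable wavenumber (Theorem \ref{Tall}). For every $c\ge c_*$, there is a wave with the wavenumber and the decay predicted by the linear theory (Theorem \ref{Tcrit}). The degree argument is given in the Appendix.

These two theorems do not identify the state behind the front. In particular, they do not exclude that a wave returns to $0$ as $\xi\to-\infty$. We determine the wake only for large $c$, and under an additional hypothesis (Theorem \ref{Twake}). Stability of the waves and no-slip plates are not considered.

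\section{Characteristic roots at the conduction state}

We begin with an elementary estimate. Let $0<\gamma_1<\pi$ and $|\re\nu|\le\gamma_1$. Then $\re K\ge j^2\pi^2+(\im\nu)^2-\gamma_1^2$, so $\nu^2/K$ is bounded. Hence every solution of \eqref{D} satisfies
\begin{equation}\label{near}
\min\{|\lambda+K|,|\lambda+\sigma K|\}\le C(\gamma_1,\sigma,R).
\end{equation}

\begin{lem}\label{Lroots}
Let $c,k>0$ and $R\ge0$.

(i) The polynomial $p_{j,s}$ has four roots with $\re\nu<0$ if $s$ is $j$-unstable, and three otherwise. It has a root on the imaginary axis only if $Rs^2=(s^2+j^2\pi^2)^3$.

(ii) For $0<\gamma_1<\pi$, only finitely many of the polynomials $p_{j,mk}$ have a root with $|\re\nu|\le\gamma_1$.
\end{lem}

\begin{proof}
(i) For real $\kappa$, put $K=j^2\pi^2+\kappa^2$ and $y=c(s-\kappa)$. Then
\[
p_{j,s}(i\kappa)=K(\sigma K^2-y^2)-\sigma R\kappa^2+i(1+\sigma)K^2y .
\]
This curve lies in the upper half-plane for $\kappa<s$ and in the lower one for $\kappa>s$. It is asymptotic to $\sigma\kappa^6$ at both ends, and at $\kappa=s$ it takes the value $\sigma(K^3-Rs^2)$. Its argument therefore increases by $0$ if this value is positive, and by $2\pi$ if it is negative. By the argument principle, the left half-plane contains three roots in the first case and four in the second.

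If the value is zero, then $is$ is the only imaginary root. It is simple, because the imaginary part above has a nonzero derivative at $\kappa=s$. Perturbing $R$ in both directions, we see that exactly three roots have $\re\nu<0$.

(ii) For such a root, $\lambda=c(imk-\nu)$ has bounded real part. By \eqref{near}, $\re K$ is bounded, hence so are $j$ and $\nu$. Using \eqref{near} again, we bound $\lambda$, and thus $m$.
\end{proof}

Now let $R>R_c$. For $0\le\gamma<\pi$, define
\[
\Lambda(\gamma)=\max\{\re\lambda:\ D_j(\lambda,\nu)=0,\ \re\nu=-\gamma,\ j\ge1\}.
\]
By \eqref{near}, the maximum is attained in a bounded set of pairs $(j,\nu)$, locally uniformly in $\gamma$. Thus $\Lambda$ is continuous. Also $\Lambda(0)>0$, since $R>R_c$.

For each $j$, the larger real part of the two roots $\lambda$ is an even subharmonic function of $\nu$ in the strip $|\re\nu|<\pi$. On each closed substrip it tends to $-\infty$ as $|\im\nu|\to\infty$. The maximum principle gives $\Lambda(\gamma)\ge\Lambda(0)$.

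Next, take $j=1$ and $\nu=-\pi+\delta(1+i)$ with $\delta\to0^+$. Then $K\sim2\pi\delta(1+i)$, and the two roots are asymptotic to the square roots of $-\sigma R\pi^2/K$. Hence $\Lambda(\gamma)\to\infty$ as $\gamma\to\pi$. We may therefore set
\begin{equation}\label{cstar}
c_*=\min_{0<\gamma<\pi}\frac{\Lambda(\gamma)}{\gamma}>0,\qquad
\gamma_c=\min\{\gamma>0:\Lambda(\gamma)=c\gamma\}\quad\text{for } c\ge c_* .
\end{equation}

\begin{lem}\label{Lcrit}
Let $R>R_c$ and $c\ge c_*$. Every $p_{j,s}$ has at least three roots with $\re\nu\le-\gamma_c$. Moreover, there are $J\ge1$ and a $J$-unstable wavenumber $k_c>0$ such that $p_{J,k_c}$ has four roots with $\re\nu\le-\gamma_c$, at least one of which satisfies $\re\nu=-\gamma_c$.
\end{lem}

\begin{proof}
For $\re\mu\ge0$, consider the six roots $\nu$ of $D_j(\mu-c\nu,\nu)$. Let $|\mu|\to\infty$ in this half-plane. Dividing the polynomial by $\mu^2$, we see that two roots tend to $\pm j\pi$. Rescaling $\nu$ by $|\mu|^{1/2}$, we see that the other four are asymptotic to $\pm\sqrt\mu$ and $\pm\sqrt{\mu/\sigma}$.

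A root with $\re\nu=-\gamma_c$ forces $\re\mu\le\Lambda(\gamma_c)-c\gamma_c=0$. So for $\re\mu>0$ there is no root on this line, and there are three on each side of it. Letting $\mu\to ics$ proves the first assertion.

Let $r_j(\mu)$ be the fourth smallest real part of a root. This function is continuous on $\re\mu\ge0$, tends to $j\pi$ at infinity, and exceeds $-\gamma_c$ when $\re\mu>0$. Take $\gamma_n\uparrow\gamma_c$. Since $\Lambda(\gamma_n)>c\gamma_n$, there are bounded integers $j_n$ and numbers $\mu_n$ with $\re\mu_n>0$ for which some root has real part $-\gamma_n$. That root lies to the right of the line $\re\nu=-\gamma_c$, so $r_{j_n}(\mu_n)\le-\gamma_n$.

Along a subsequence, $j_n=J$. Then $\min r_J=-\gamma_c$, and the minimum can only be attained at a point $\mu=ics$ with $s$ real. By Lemma \ref{Lroots}(i), $s$ is $J$-unstable, and in particular $s\ne0$. Complex conjugation allows us to take $k_c=|s|$.
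\end{proof}

\begin{rem}\label{Rms}
For the root on the critical line, $\lambda=c(ik_c-\nu)$ attains $\Lambda(\gamma_c)$, and $k_c=\im(\lambda+c\nu)/c$. Suppose that $c=c_*$, and that the maximum is attained at a single simple root $\lambda$, up to conjugation. Then \eqref{cstar} gives $d\lambda/d\nu=-c_*$ and $\re(\lambda+c_*\nu)=0$. These are the marginal stability conditions of \cite{DL,vS}, and $k_c$ is the wavenumber predicted there.
\end{rem}

\section{Existence of waves and their decay at $+\infty$}

In this section $c,k,J,\gamma$ are fixed and satisfy (H1) and (H2). Choose a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. With $\mathcal D=c(k\partial_\tau-\partial_\xi)$, we consider the equation
\begin{equation}\label{P}
L_\chi V+N(V)=0,
\end{equation}
where
\[
L_\chi V=\begin{pmatrix}\mathcal D\omega-\sigma\Delta\omega-\sigma R(\chi\theta)_\xi\\ \mathcal D\theta-\Delta\theta-\psi_\xi\end{pmatrix},
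\qquad N(V)=u\cdot\nabla V .
\]
We write $L_1$ and $L_0$ for the operators with $\chi$ replaced by the constants $1$ and $0$. The profiles of waves solve $L_1V+N(V)=0$.

The stream function is always recovered from $\omega$ through the Dirichlet Green function $G$ of the strip. For $P=(x,z)$ and $P'=(x',z')$, it satisfies
\begin{equation}\label{G}
|\nabla G(P,P')|\le C\big(1+|P-P'|^{-1}\big)e^{-\pi|x-x'|}.
\end{equation}

Our first lemma is an a priori bound. Its proof uses a weight whose rate depends on the size of the solution, a device taken from the theory of nondecaying flows; see \cite{Z}.

\begin{lem}\label{Lbound}
Let $U$ be a smooth solution, defined for all $t\in\R$ and bounded with its derivatives, of \eqref{B} with $\theta_x$ replaced by $g_x$. Here $g$ is one of $\theta$, $\chi(x-ct)\theta$ and $0$. Then $U$, $u$ and each of their derivatives are bounded by constants independent of $U$. If $g=\theta$, these constants depend only on $\sigma$, $R$ and the order of the derivative. If $g=0$, then $u=0$.
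\end{lem}

\begin{proof}
The temperature $T=1-z+\theta$ solves $T_t+u\cdot\nabla T=\Delta T$, with boundary values $1$ and $0$. Suppose that $\sup T>1$. A limit of translates in $(t,x)$ then attains this supremum at an interior point, which contradicts the strong maximum principle. In the same way $T\ge0$. Hence $|\theta|\le1$ and $|g|\le1$.

Let $M=\|u\|_\infty$, which we may assume positive. Put $\varepsilon=\min\{1,\sigma/M\}$ and $\varphi=e^{-\varepsilon|x-x_0|}$, and define
\[
E(t)=\int\varphi\,\omega^4,\qquad F(t)=\int\varphi\,\omega^2|\nabla\omega|^2,
\]
with integrals over the strip. The Poincar\'e inequality in $z$, applied to $\omega^2$, gives $2E\le F$. We also have $\int\varphi\omega^2\le(2E/\varepsilon)^{1/2}$. Multiplying the vorticity equation by $\varphi\omega^3$, we get
\begin{align*}
\tfrac14E'&=\int\Big[\tfrac14\varphi'u_1\omega^4-3\sigma\varphi\omega^2|\nabla\omega|^2-\sigma\varphi'\omega^3\omega_x
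-\sigma Rg\,(3\varphi\omega^2\omega_x+\varphi'\omega^3)\Big]\\
&\le\sigma\Big[\tfrac14E-2F+4R\|g\|_\infty F^{1/2}\Big(\int\varphi\omega^2\Big)^{1/2}\Big]\\
&\le\sigma\Big[-2E+5R^2\|g\|_\infty^2(2E/\varepsilon)^{1/2}\Big].
\end{align*}
Since $E$ is bounded on $\R$, it follows that $E\le13R^4\|g\|^4_\infty/\varepsilon$ for all $t$ and $x_0$. By \eqref{G} and H\"older's inequality, $M$ is at most a constant times the supremum of the $L^4$ norms of $\omega$ on unit squares. Therefore
\[
M^4\le CR^4\|g\|_\infty^4(1+M/\sigma).
\]
This bounds $M$, and gives $M=0$ if $g=0$. It also bounds the local $L^4$ norms of $\omega$.

Both equations are now heat equations with bounded drift, and after the odd extension there is no boundary. The interior $L^q$ estimates \cite{LSU}, applied first to $\theta$ and then to $\omega$, bound $U$ and $\nabla U$ in H\"older norms. Together with \eqref{G}, Schauder estimates give the higher derivatives by induction.
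\end{proof}

We now introduce the function spaces. By Lemma \ref{Lroots}, we can fix $\beta\in(0,\gamma]$ such that the polynomials $p_{j,mk}$ with $R$ replaced by $0$ have no roots with $0\le\re\nu\le\beta$. Each of them then has three roots with $\re\nu>\beta$. Set
\[
w_+=e^{\gamma\xi},\qquad w_-=e^{-\beta\xi},\qquad w=w_++w_- .
\]
Let $\rho$ be any of these weights, so that $|\rho'|\le\gamma\rho$ and $|\rho''|\le\gamma^2\rho$. We denote by $Y(\rho)$ the Hilbert space of real pairs $V$ of class $J$ with $\rho V\in L^2$, the integral being over one period in $\tau$ and $z$ and over $\xi\in\R$. We denote by $X(\rho)$ the Hilbert space of those $V\in Y(\rho)$ for which $\rho V_\tau$, $\rho\nabla V$ and $\rho\nabla^2V$ are also in $L^2$. We abbreviate $X=X(w)$ and $Y=Y(w)$.

If $V\in X(\rho)$, then $\rho V$ is continuous in $\tau$ with values in $H^1\subset L^4$. Since $\gamma<\pi$, estimate \eqref{G} yields
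\begin{equation}\label{u}
\|\rho u\|_\infty\le C\|V\|_{X(\rho)} .
\end{equation}

\begin{lem}\label{Llin}
The operators $L_1:X(w_+)\to Y(w_+)$ and $L_0:X(w_-)\to Y(w_-)$ are isomorphisms. The operator $L_\chi:X\to Y$ is Fredholm, and for some $n_0$ it is an isomorphism on the closed span of the modes with $|m|+j\ge n_0$. Its index is nonnegative on each mode, and positive on at least one.
\end{lem}

\begin{proof}
All three operators preserve the modes. The modulus of the symbol of $\mathcal D-\sigma\Delta$, and of $\mathcal D-\Delta$, is comparable to $|m|+\kappa^2+j^2$, where $\kappa$ is dual to $\xi$. On the mode $(m,j)$, the map $\omega\mapsto\psi_\xi$ is convolution with $\frac12\,\mathrm{sgn}(\xi)e^{-j\pi|\xi|}$. It is thus bounded in each weighted $L^2$ space, uniformly in the mode.

After conjugation with the weight, each operator therefore equals $\mathrm{diag}(\mathcal D-\sigma\Delta,\mathcal D-\Delta)$ plus a term bounded by $C(\|V\|_2+\|V_\xi\|_2)$. The quotient $(1+|\kappa|)/(|m|+\kappa^2+j^2)$ tends to $0$ as $|m|+j\to\infty$, uniformly in $\kappa$. A Neumann series now gives invertibility on the modes with $|m|+j\ge n_0$.

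Finitely many modes remain. On each of them, $L_1$ has a matrix symbol with determinant $p_{j,mk}(\nu)/K$. By (H1), this does not vanish on $\re\nu=-\gamma$, so the Fourier transform inverts $L_1$. The same argument applies to $L_0$ on the line $\re\nu=\beta$.

To compute the index of $L_\chi$ on a mode, we add the unknown $\psi$ and the equation $\psi''-j^2\pi^2\psi=\omega$, which does not change the index. We obtain a linear ordinary differential system of order six, with constant coefficients outside $[-1,0]$. Let $n$ be the number of roots of $p_{j,mk}$ with $\re\nu<-\gamma$. The solutions which belong to the weighted space near $+\infty$ form a space of dimension $n$. Those which belong to it near $-\infty$ form a space of dimension $3$. By the Fredholm theorem for asymptotically hyperbolic systems \cite{Pa}, the complex index is $n+3-6=n-3$. The conclusion follows from (H1) and (H2).
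\end{proof}

\begin{lem}\label{Lunb}
The set of solutions of \eqref{P} is unbounded in $X$.
\end{lem}

\begin{proof}
We verify the assumptions of Theorem \ref{TA} in the Appendix.

The map $N:X\to Y$ is completely continuous. Indeed, let $V_n\to V$ weakly in $X$. Then $\nabla V_n\to\nabla V$ in the unweighted space $L^2$, by local compactness and because $w\to\infty$ at both ends. By \eqref{u}, the functions $wu_n$ are uniformly bounded and $u_n\to u$ pointwise. Hence both terms on the right of
\[
w\big(N(V_n)-N(V)\big)=wu_n\cdot\nabla(V_n-V)+(u_n-u)\cdot w\nabla V
\]
tend to zero in $L^2$.

For $i\ge0$, let $X_i\subset X$ and $Y_i\subset Y$ consist of the functions which contain only modes with $j$ divisible by $2^iJ$. On these subspaces, the translation $z\mapsto z+1/(2^iJ)$ multiplies $\sin j\pi z$ by $(-1)^{j/(2^iJ)}$. It is an orthogonal involution, with fixed subspaces $X_{i+1}$ and $Y_{i+1}$. Both $L_\chi$ and $N$ preserve oddness in $z$ and commute with translations in $z$ and $\tau$. Hence they map $X_i$ into $Y_i$ and commute with this involution.

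Choose $r$ such that $q=2^rJ$ satisfies $q\ge n_0$ and $(\pi q)^4>R$. By Lemma \ref{Llin}, $L_\chi:X_r\to Y_r$ is an isomorphism, and the conditions on the indices hold. Finally, let $V\in X_r$ solve $L_\chi V+sN(V)=0$ for some $s\in[0,1]$. We multiply the two equations by $\omega$ and $\theta$, and integrate over all variables. This gives
\[
\|\nabla\omega\|_2\le R\|\theta\|_2,\qquad \|\nabla\theta\|_2^2\le\|\psi_\xi\|_2\|\theta\|_2 .
\]
Since only modes with $j\ge q$ occur,
\[
(\pi q)^2\|\theta\|_2\le\|\psi_\xi\|_2\le(\pi q)^{-2}\|\nabla\omega\|_2\le(\pi q)^{-2}R\|\theta\|_2 .
\]
Thus $V=0$, and Theorem \ref{TA} applies.
\end{proof}

By \eqref{u} and interior regularity, every solution $V\in X$ of \eqref{P} is smooth and bounded with its derivatives. Lemma \ref{Lbound} therefore applies to it, through the change of variables \eqref{W}. We next estimate its tails.

\begin{lem}\label{Ltail}
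There are $\eta,b,C>0$ with the following properties, for every solution $V\in X$ of \eqref{P}.

(i) If $a\ge0$ and $|u|\le\eta$ for $\xi\ge a$, then the norm of $V$ in $X(w_+)$, taken over $\xi\ge a+1$, is at most $Ce^{\gamma a}$.

(ii) The norm of $V$ in $X(w_-)$, taken over $\xi\le-b-1$, is at most $C$.
\end{lem}

\begin{proof}
(i) Let $\zeta(\xi)=\chi(\xi-a-1)$. Since $\chi=1$ on the support of $\zeta$,
\[
L_1(\zeta V)=-u\cdot\nabla(\zeta V)+f,\qquad f=u_1\zeta'V+[L_1,\zeta]V .
\]
The local terms in $f$ are supported in $a\le\xi\le a+1$, and they are uniformly bounded by Lemma \ref{Lbound}. The only nonlocal term is the commutator of $\zeta$ with $\omega\mapsto\psi_\xi$. Its $L^2$ norm in $(\tau,z)$ is at most
\[
C\int_\R e^{-\pi|\xi-y|}\,|\zeta(y)-\zeta(\xi)|\,dy\le Ce^{-\pi|\xi-a|}.
\]
Hence $\|f\|_{Y(w_+)}\le Ce^{\gamma a}$, and Lemma \ref{Llin} gives
\[
\|\zeta V\|_{X(w_+)}\le C\eta\|\zeta V\|_{X(w_+)}+Ce^{\gamma a}.
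\]
The norm on the left is finite, so (i) follows if $\eta$ is small.

(ii) We claim that, given $\eta$, there is $b\ge1$ such that $|u|\le\eta$ for $\xi\le-b$, for all solutions. Otherwise, there are solutions $V_n$ and points with $\xi_n\to-\infty$ at which $|u_n|>\eta$. By Lemma \ref{Lbound} and \eqref{G}, a subsequence of the translates $V_n(\cdot,\cdot+\xi_n,\cdot)$ converges locally, together with the velocities. The limit is a bounded solution with $g=0$ and $u\ne0$, which contradicts Lemma \ref{Lbound}. We now repeat the proof of (i) with $L_0$, $w_-$ and $\zeta(\xi)=1-\chi(\xi+b)$.
\end{proof}

\begin{thm}\label{Tex}
Assume (H1) and (H2). Then \eqref{B} has a wave of class $J$ with speed $c$ and wavenumber $k$. Its profile belongs to $X(w_+)$ and satisfies
\begin{equation}\label{dec}
|u|+|V|+|\nabla V|\le Ce^{-\gamma\xi}.
\end{equation}
\end{thm}

\begin{proof}
By Lemma \ref{Lunb}, there are solutions $V_n$ of \eqref{P} with $\|V_n\|_X\to\infty$. Let $a_n$ be the least $a\ge0$ such that $|u_n|\le\eta$ for $\xi\ge a$. It exists because of \eqref{u}.

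Suppose that a subsequence of $(a_n)$ were bounded. Lemma \ref{Ltail} would bound both tails of $V_n$, and Lemma \ref{Lbound} would bound the part between them. Then $\|V_n\|_X$ would be bounded along this subsequence. Hence $a_n\to\infty$, and $\max_{\tau,z}|u_n(\tau,a_n,z)|=\eta$ for large $n$.

By Lemma \ref{Lbound}, a subsequence of $V_n(\cdot,\cdot+a_n,\cdot)$ converges in $C^\infty_{\rm loc}$ to a function $V$ of class $J$, bounded with all its derivatives. The velocities converge as well, by \eqref{G}. Since $\chi(\cdot+a_n)\to1$, the limit solves $L_1V+N(V)=0$. It is not zero, because $\max_{\tau,z}|u(\tau,0,z)|=\eta$.

Lemma \ref{Ltail}(i) and Fatou's lemma show that the norm of $V$ in $X(w_+)$ is finite over $\xi\ge1$. It is finite over $\xi\le1$ because $V$ and its derivatives are bounded. Now \eqref{u} gives $|u|\le Ce^{-\gamma\xi}$. The interior estimates for linear parabolic equations, applied first to $\theta$ and then to $\omega$, complete the proof of \eqref{dec}.
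\end{proof}

\section{Modulation of the waves}

The definition of a wave allows profiles which are independent of $\tau$. For waves of class $J$, this can only happen at large Rayleigh numbers and small speeds.

\begin{thm}\label{Tmod}
If \eqref{B} has a rigid wave of class $J$ with speed $c$, then
\[
R\ge16R_c\qquad\text{and}\qquad c\le\frac{\sqrt R}{2\pi}.
\]
\end{thm}

\begin{proof}
A rigid wave of class $J$ contains only modes $(0,j)$ with $j/J$ even, so $j\ge2$. For small $\varepsilon>0$, put $h=1/\cosh(\varepsilon\xi)$, $\tilde\psi=h\psi$ and $\tilde\theta=h\theta$. Define
\[
A=\|\nabla\tilde\theta\|_2,\qquad B=\|\Delta\tilde\psi\|_2,\qquad I=\int\tilde\psi_\xi\tilde\theta,\qquad S=A^2+B^2>0 .
\]
By the Poincar\'e inequality, $S$ controls $\|\tilde\theta\|_{H^1}^2+\|\tilde\psi\|^2_{H^2}$.

We test the temperature equation with $h^2\theta$, the vorticity equation with $h^2\psi$, and the temperature equation with $h^2\psi$. Since $\mathrm{div}\,u=0$ and $u\cdot\nabla\psi=0$, the convective terms are
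\[
-\int hh'u_1\theta^2,\qquad-2\int hh'u_1\psi\omega,\qquad-2\int hh'u_1\psi\theta .
\]
They are $O(\varepsilon S)$, because $u$ is bounded. So are all other terms in which a derivative falls on $h$. We obtain
\begin{gather*}
A^2=I+O(\varepsilon S),\qquad B^2=RI+O(\varepsilon S),\\
cI=-\int\nabla\tilde\theta\cdot\nabla\tilde\psi+O(\varepsilon S).
\end{gather*}
The first two relations show that $AB$ is comparable to $S$, and that $I/(AB)\to R^{-1/2}$ as $\varepsilon\to0$.

For $j\ge2$ we have $(\kappa^2+j^2\pi^2)^3\ge16R_c\kappa^2$. By Plancherel's theorem, $I\le(16R_c)^{-1/2}AB$, which proves the first inequality. Similarly $\|\nabla\tilde\psi\|_2\le B/(2\pi)$. The third relation then gives $cI\le AB/(2\pi)+O(\varepsilon S)$, which proves the second.
\end{proof}

\section{Applications}

\subsection{Waves of arbitrary speed and wavenumber}

\begin{thm}\label{Tall}
Let $\sigma>0$ and $R>R_c$. For every $c>0$ and every $k>0$ with $Rk^2>(k^2+\pi^2)^3$, system \eqref{B} has a wave of class $1$ with speed $c$ and wavenumber $k$, which decays exponentially as $\xi\to+\infty$. The wave is modulated if $R<16R_c$ or $c>\sqrt R/(2\pi)$.
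\end{thm}

\begin{proof}
By Lemma \ref{Lroots}(ii), there is $\gamma\in(0,\pi)$ such that no $p_{j,mk}$ has a root with $-\gamma\le\re\nu<0$. Lemma \ref{Lroots}(i) gives (H1), and it gives (H2) with $(m,j)=(1,1)\in I_1$. Now apply Theorems \ref{Tex} and \ref{Tmod}.
\end{proof}

\subsection{The marginal stability wave}

\begin{thm}\label{Tcrit}
Let $\sigma>0$, $R>R_c$ and $c\ge c_*$. Let $\gamma_c$, $k_c$ and $J$ be given by \eqref{cstar} and Lemma \ref{Lcrit}. Then \eqref{B} has a wave of class $J$ with speed $c$ and wavenumber $k_c$ such that
\[
V=O(e^{-\gamma'\xi})\quad\text{as }\xi\to+\infty,\qquad\text{for every }\gamma'<\gamma_c .
\]
The wave is modulated if $R<16R_c$ or $c>\sqrt R/(2\pi)$.
\end{thm}

\begin{proof}
Take $k=k_c$. By Lemma \ref{Lroots}(ii), there is $\gamma\in(\gamma_c/2,\gamma_c)$ such that no $p_{j,mk}$ has a root with $-\gamma_c<\re\nu\le-\gamma$. Lemma \ref{Lcrit} gives (H1), and it gives (H2) with $(m,j)=(1,J)\in I_J$. Let $V$ be the profile provided by Theorem \ref{Tex}.

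Let $\gamma<\gamma'<\gamma_c$. The function $N(V)$ is bounded, and it is $O(e^{-2\gamma\xi})$ by \eqref{dec}. It therefore belongs to both $Y(e^{\gamma\xi})$ and $Y(e^{\gamma'\xi})$. By Lemma \ref{Llin}, $L_1$ is invertible for both weights. On each mode, its symbol is holomorphic and invertible for $-\gamma'\le\re\nu\le-\gamma$. Shifting the contour in the Fourier inversion formula, we see that the two inverses agree on $N(V)$.

Thus $V=-L_1^{-1}N(V)$ belongs to $X(e^{\gamma'\xi})$. The pointwise bound follows as in the proof of Theorem \ref{Tex}, and the last assertion follows from Theorem \ref{Tmod}.
\end{proof}

\subsection{The wake of fast waves}

For reaction-diffusion equations, fast waves follow the orbits of the system without diffusion; see e.g.\ \cite{FHW}. Here that role is played by convection in a periodic cell.

Fix an unstable wavenumber $k$, and put $\ell=2\pi/k$ and $Q=[0,\ell]\times[0,1]$. Let $\mathcal C$ be the space of continuous pairs $U(x,z)$ which are odd and $2$-periodic in $z$ and satisfy $U(x+\ell/2,z+1)=U(x,z)$. We write $|\cdot|_Q$ for the maximum norm on $Q$, and $d_Q$ for the associated distance. System \eqref{B} defines a smooth semiflow on $\mathcal C$, about which we assume:
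\begin{description}
\item[(H3)] the equilibrium $0$ is hyperbolic, and there is a compact invariant set $\mathcal K\subset\mathcal C\setminus\{0\}$ which attracts a neighbourhood of itself uniformly, and which attracts every nonzero solution that tends to $0$ as $t\to-\infty$.
\end{description}
The typical example of $\mathcal K$ is the circle of translates of a stable pair of rolls. Condition (H3) involves only the periodic cell, and it does not restrict the amplitude of the flow.

\begin{thm}\label{Twake}
Assume (H3). For every $\varepsilon>0$ there is $c_0$ such that each wave of class $1$ with wavenumber $k$ and speed $c\ge c_0$ satisfies
\[
\limsup_{t\to+\infty}d_Q(U(t),\mathcal K)\le\varepsilon .
\]
In particular, for large $c$ the waves of Theorem \ref{Tall} leave persistent convection behind them.
\end{thm}

\begin{proof}
We may assume that $\mathcal K$ uniformly attracts its closed $\varepsilon$-neighbourhood. Suppose that the conclusion fails for waves $U_n$ with speeds $c_n\to\infty$. They satisfy
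\begin{equation}\label{puls}
U_n\big(t+\ell/(2c_n),x+\ell/2,z+1\big)=U_n(t,x,z).
\end{equation}
The bounds of Lemma \ref{Lbound} do not depend on $n$. Hence every sequence of time translates of the $U_n$ has a subsequence which converges in $C^\infty_{\rm loc}$. By \eqref{puls}, the limit is a complete bounded orbit in $\mathcal C$.

Put $\delta_n=\|U_n\|_\infty$, which equals $\sup_t|U_n(t)|_Q$ by \eqref{puls}. Suppose that $\delta_n\to0$ along a subsequence. By \eqref{G} and interior estimates, suitable time translates of $U_n/\delta_n$ would converge to a nonzero complete bounded orbit of the linearized system in $\mathcal C$. This is impossible, since $0$ is hyperbolic.

We can therefore fix $0<\delta<\inf\delta_n$. By the saddle point property \cite{He}, we may take $\delta$ so small that every orbit in $\mathcal C$ with $|U(t)|_Q\le\delta$ for $t\le0$ tends to $0$ as $t\to-\infty$.

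Since $|U_n(t)|_Q\to0$ as $t\to-\infty$, there is a first time $t_n$ with $|U_n(t_n)|_Q=\delta$. Along a subsequence, $U_n(t_n+\cdot)$ converges to a nonzero orbit $U^*$ which tends to $0$ as $t\to-\infty$. By (H3), there is $T$ such that $d_Q(U^*(t),\mathcal K)<\varepsilon/2$ for all $t\ge T$.

For large $n$, let $s_n$ be the first time after $t_n+T$ at which $d_Q(U_n(s_n),\mathcal K)=\varepsilon$. Then $s_n-t_n\to\infty$. A limit of $U_n(s_n+\cdot)$ is thus an orbit which stays within distance $\varepsilon$ of $\mathcal K$ for all $t\le0$, and is at distance exactly $\varepsilon$ at $t=0$. This contradicts the uniform attraction.
\end{proof}

\section{Appendix}

We prove here the topological result used in Lemma \ref{Lunb}. It rests on a known congruence of Borsuk--Smith type for the Leray--Schauder degree (cf.\ \cite{N}). We include a short proof by transversality.

\begin{lem}\label{LA}
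Let $g$ be an orthogonal involution of a real Hilbert space $X$, with fixed subspace $X^g$, and let $B$ be an open ball centred at $0$. Let $\Phi$ be a compact perturbation of the identity which commutes with $g$ and has no zeros on $\partial B$. Then
\[
\deg(\Phi,B,0)\equiv\deg(\Phi|_{X^g},B\cap X^g,0)\pmod2 .
\]
\end{lem}

\begin{proof}
We approximate the compact part of $\Phi$ by a map $C$ with finite-dimensional range, and replace $C$ by $\frac12(C+gCg)$. This reduces the problem to $X=\R^a\times\R^b$ with $g(x,y)=(x,-y)$. In the same way, we may assume that $\Phi=(\Phi_1,\Phi_2)$ is smooth. Note that $\Phi_2(x,0)=0$.

For small $e\in\R^a$ and $A\in\R^{b\times b}$, the map $\Psi(x,y)=\Phi(x,y)+(e,Ay)$ commutes with $g$ and has the same two degrees. On $\{y\ne0\}$, its derivative with respect to $(e,A)$ is onto. By Sard's theorem, for almost all $(e,A)$ the zeros of $\Psi$ with $y\ne0$ are nondegenerate.

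For almost all $e$, the map $\Phi_1(\cdot,0)+e$ has finitely many zeros in the ball, all nondegenerate. At these points $D\Psi$ is block diagonal, and its second block $\partial_y\Phi_2+A$ is invertible for almost all $A$. We may thus assume that all zeros of $\Psi$ in $B$ are nondegenerate. Modulo $2$, each degree is then a number of zeros, and the zeros with $y\ne0$ come in pairs.
\end{proof}

\begin{thm}\label{TA}
Let $X=X_0\supset\dots\supset X_r$ and $Y=Y_0\supset\dots\supset Y_r$ be chains of closed subspaces of real Hilbert spaces. Write $X_i=X_i^-\oplus X_{i+1}$ and $Y_i=Y_i^-\oplus Y_{i+1}$, with orthogonal sums, and let $g_i$ act as $-1$ on the first summands and as $1$ on the second. Let $L:X\to Y$ be a linear Fredholm operator, and let $N:X\to Y$ be completely continuous. Assume that:

(i) $L$ and $N$ map $X_i$ into $Y_i$ for $i\le r$, and commute with $g_i$ on $X_i$ for $i<r$;

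(ii) the indices $d_i$ of $L:X_i^-\to Y_i^-$ are nonnegative, and not all zero;

(iii) $L:X_r\to Y_r$ is an isomorphism, and for $0\le s\le1$ the only zero of $L+sN$ in $X_r$ is $0$.

\noindent Then the set of zeros of $L+N$ is unbounded.
\end{thm}

\begin{proof}
Suppose that all zeros lie in an open ball $B$ centred at $0$. As a map from $X_i^-$ to $Y_i^-\times\R^{d_i}$, the operator $(L,0)$ has index zero. Adding an operator of finite rank, we turn it into an isomorphism $A_i$. Let $d=\sum d_i>0$, and let $A:X\to Y\times\R^d$ be the direct sum of the $A_i$ and of $L|_{X_r}$. Define
\[
\Phi(V)=A^{-1}\big(LV+N(V),0\big).
\]
This is a compact perturbation of the identity, with the same zeros as $L+N$. It maps each $X_i$ into itself, and it commutes with $g_i$ on $X_i$ for $i<r$.

By (iii), $\deg(\Phi|_{X_r},B\cap X_r,0)=1$. Applying Lemma \ref{LA} $r$ times, we find that $\deg(\Phi,B,0)$ is odd. Hence $\Phi(B)$ contains a neighbourhood of $0$. But the range of $\Phi$ lies in the proper subspace $A^{-1}(Y\times\{0\})$, which is a contradiction.
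\end{proof}

\end{document}
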